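# Persistent laminations from Seifert matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A positive real root of the Alexander polynomial of a knot $K\subset S^3$ gives rise to a lamination in the exterior of $K$. It extends to a co-oriented taut foliation in every non-trivial surgery on $K$, apart from the reducible surgery on a cable knot. The lamination is a limit of least-cost surfaces in a solvable cover. We also show that Brittenham's persistent laminations extend to taut foliations when they are built from a least genus Seifert surface.

## §0 Introduction

A lamination in a knot exterior is *persistent* if it is essential after every non-trivial Dehn surgery. The surgered manifolds are then covered by $\mathbb R^3$ [GO], a conclusion known as strong Property P. Brittenham [Br2] used an incompressible Seifert surface of one knot to build persistent laminations for an infinite family of other knots.

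The question has since shifted to taut foliations. Delman and Roberts [DR1] call a knot *persistently foliar* if every non-meridional slope is realized by a co-oriented taut foliation of its exterior. They conjecture that this holds for every knot with no non-trivial L-space surgery and no reducible surgery. It is known for:

- fibered knots with fractional Dehn twist coefficient zero [Ro];
- many composite knots, and plumbings with a twisted band [DR1], [DR2];
- knots with suitable diagrams [Sa];
- $(1,1)$-knots which are not L-space knots [Ly].

Delman and Roberts have also announced the alternating and Montesinos cases. For an arbitrary non-trivial knot, Li and Roberts [LR] realize an interval of slopes around $0$.

Each of these persistence results starts from a special surface, diagram or monodromy. In this paper we need only a Seifert matrix. Write $K(r)$ for $r$-surgery on $K$. All our slopes are rational.

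**Theorem A.** *Suppose the Alexander polynomial of a knot $K\subset S^3$ has a positive real root. Then the exterior of $K$ contains a lamination $\Lambda$ such that, for every $r\neq 1/0$, the manifold $K(r)$ has a co-oriented taut foliation containing $\Lambda$. The only exception occurs when $K$ is a cable knot and $r$ is the cabling slope. If $K$ is hyperbolic, the foliation can be chosen transverse to the core of the surgery.*

So such a knot, if not a cable, has a persistent lamination and strong Property P, and satisfies the cabling conjecture. If it is hyperbolic, the conjecture of Delman and Roberts holds for it at every rational slope.

The closest results we know under this hypothesis are two. Clay and Rolfsen [CR] show that such a knot has no L-space surgery. Gao [Gao] shows that a simple positive root, with a further rigidity assumption, gives left-orderable surgeries for an interval of slopes ending at $0$.

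Theorem A is a special case of the following.

**Theorem B.** *The conclusions of Theorem A hold whenever the knot group acts on $\mathbb R$ by orientation-preserving homeomorphisms, with amenable image, so that some point is fixed by the peripheral subgroup but not by the whole group.*

The last step of the proof also applies to Brittenham's own laminations.

**Theorem C.** *Let $K'$ be a knot built as in [Br2] from a least genus Seifert surface. Then Brittenham's lamination extends to a co-oriented taut foliation of $K'(r)$ for every $r\neq1/0$.*

Several ingredients are borrowed. The exchange arguments descend from [FHS] and [JR]. Producing an invariant family from ordered minimizers is familiar from the theory of plane-like minimal surfaces [CL]. Our treatment of parallel normal disks follows [FO], [Oe] and [La]. The passage from lamination to foliations is Gabai's [Ga1], [Ga2], used much as in [DR2].

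## §1 The motivating example

We refer to [GO] for laminations and to [Ga1] for sutured manifolds. Throughout, $X$ is the exterior of $K$.

The construction of [Br2] grew out of a lamination found by Oertel in the exterior of the knot $6_1$ (see [Br1]). It is carried by a branched surface with one sector and branch equation $a=a+a$. This has no positive solution. It acquires one, $a=a/2+a/2$, if weights may be rescaled around loops, as for affine laminations [HO]. Meanwhile $2$ is a root of the Alexander polynomial $2t^2-5t+2$ of $6_1$. This suggests starting from the root and looking for the lamination.

By an observation of de Rham [dR], a root $t>0$ of $\Delta_K$ gives an action on the line. Note that $t\ne1$. Send each Wirtinger generator $x_i$ to the dilation of $\mathbb R$ with ratio $t$ and fixed point $b_i$. The relation $x_k=x_jx_ix_j^{-1}$ becomes
$$b_k=t\,b_i+(1-t)\,b_j .$$
These are the rows of the Alexander matrix at $t$, so there is a non-constant solution, and we may take $b_1=0$. The peripheral subgroup containing $x_1$ commutes with $x_1$, so it fixes $0$. Some $x_i$ moves $0$. The image is metabelian, hence amenable. Thus Theorem B implies Theorem A.

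One would now like to minimize the Euler characteristic of an affine lamination dual to this action. But when weights rescale there is no total to minimize. We will instead minimize in a cover, one level of $\mathbb R$ at a time, and show that the answers fit together.

## §2 The constructions

Fix an action as in Theorem B, with distinguished point $0$ and image $\Gamma$. Let $\hat X\to X$ be the regular cover with deck group $\Gamma$, and call the components of $\partial\hat X$ *cusps*. One cusp $T_0$ has as its stabilizer the image of the peripheral subgroup. So $h(gT_0)=g(0)$ defines an equivariant, non-constant *height* on the cusps.

Choose an ideal triangulation of $X$, viewed as a decomposition into truncated tetrahedra, and lift it to $\hat X$. *Edges* and *faces* are always those not lying in the boundary. Surfaces are taken transverse to the triangulation.

### Cost

For a compact surface $F$, put $w_e(F)=|F\cap e|$, and let $w(F)=\sum_e w_e(F)$ be its *weight*. Fix $\varepsilon>0$, to be specified in §3. The *cost* of $F$ is
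$$c(F)=-\chi(F)+\varepsilon\, w(F).$$

We need an invariant way to break ties. The group $\Gamma$ is left-orderable and acts freely on the edges, so the edges have a $\Gamma$-invariant total order. Order the finitely supported integer vectors indexed by the edges according to the sign of the last non-zero entry. Compare the pairs
$$\kappa(F)=\bigl(c(F),\,(w_e(F))_e\bigr)$$
lexicographically. This order is compatible with addition and with the action of $\Gamma$.

A *region* is a 3-submanifold $C$, closed in $\hat X$, whose frontier $\operatorname{fr}C$ is a properly embedded surface with no sphere components. If some closed components of a frontier bound a compact piece of $\operatorname{int}\hat X$, we may *delete* them by taking the symmetric difference with that piece. This applies to any sphere, since $\hat X$ is irreducible.

Suppose a disk $D\subset\operatorname{int}\hat X$ meets $F=\operatorname{fr}C$ exactly in $\partial D$. Compressing along $D$ and deleting spheres has one of three outcomes.

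- (a) No sphere appears, and the cost changes by $-2+2\varepsilon w(D)$.
- (b) $\partial D$ bounds a disk $D'\subset F$, and $D'$ is replaced by $D$.
- (c) A torus component of $F$ is deleted.

We *normalize* a compact frontier by Haken's procedure, keeping its boundary fixed. No step increases $-\chi$ or any $w_e$. Any step which changes the arcs in the faces lowers some $w_e$. The result meets each tetrahedron in disks, and these are triangles and quadrilaterals in the tetrahedra missing its boundary.

### Compact minimizers

Let $O$ be a compact subsurface of $\partial\hat X$. A *minimizer for $O$* is a compact region $C$ with $C\cap\partial\hat X=O$ for which $\kappa(\operatorname{fr}C)$ is least.

**Lemma 1.** *Minimizers exist. Any two normalized minimizers for $O$ are normally isotopic on the tetrahedra missing $\partial O$.*

*Proof.* Any candidate frontier $F$ has $\chi(F)\le|\partial O|$, so a bound on $c(F)$ bounds $w(F)$. Normalize, and discard the components of $C$ missing $O$. This does not raise $\kappa$.

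Now every tetrahedron meeting $C$ either meets $O$ or has an edge crossed by $F$. So $C$ lies in boundedly many tetrahedra, and hence within bounded distance of $O$. Only finitely many values of $\kappa$ remain, so there is a least one. Two minimizers have the same $w_e$, and these numbers determine the normal disks. ∎

Write $C(O)$ for a normalized minimizer. Then $gC(O)$ is one for $gO$.

**Lemma 2.** *If $O\subset\operatorname{int}O'$, then on the tetrahedra missing $\partial O\cup\partial O'$ we can normally isotope $C(O)$ into $C(O')$, with disjoint frontiers.*

*Proof.* Choose minimizers $C,C'$ for $O,O'$ whose frontiers $F,F'$ are transverse and meet in the fewest circles, all missing the edges. A *patch* is a disk in $F$ or $F'$ bounded by one of these circles.

We claim that every patch has $\varepsilon w\ge1$. If not, take a patch $D$ of least $\kappa$, and innermost among such. Then $\varepsilon w(D)<1$. Say $D\subset F'$, the other case being the same, and compress $F$ along $D$. Outcome (a) lowers the cost. In outcome (b) the disk $D'$ is a patch, so $\kappa(D)\le\kappa(D')$. Thus (b) and (c) both give a minimizer with fewer circles of intersection. This proves the claim.

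The frontiers of $C\cap C'$ and $C\cup C'$ arise by cut and paste. Their values of $\kappa$ therefore sum to $\kappa(F)+\kappa(F')$. A sphere in either would contain two patches, so it would have $\varepsilon w\ge2$, and deleting it would strictly lower $\kappa$. By minimality there is no such sphere, and $C\cap C'$ and $C\cup C'$ are minimizers for $O$ and $O'$. After rounding corners they are nested, with disjoint frontiers.

Normalizing a minimizer cannot change its arcs in the faces. So, on the tetrahedra in question, the two normalized frontiers have disjoint boundary curves. These span disjoint normal disks. The resulting regions are nested along the edges, and so are nested. ∎

### Passing to the limit

Suppose a region $C$ is changed inside a compact subset of $\operatorname{int}\hat X$. The change in cost makes sense even if $\operatorname{fr}C$ is not compact. Call $C$ *minimizing* if this change is non-negative whenever the result is a region. The change is then also non-negative if every sphere created has $\varepsilon w\geq2$, since such spheres can be deleted at no cost.

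Each $C(O)$ is minimizing, and so is the closed complement of a minimizing region.

Normal disks cut a tetrahedron into *cells*. All but at most six are *product cells*, lying between parallel disks.

**Lemma 3.** *There is $n=n(\varepsilon)$ with the following property. Suppose the frontier of a minimizing region is normal within $n$ steps of a tetrahedron $\Delta$. Then from any product cell in $\Delta$ one reaches a non-product cell by crossing at most $n$ faces. In particular, the number of normal disks in $\Delta$ is bounded in terms of $\varepsilon$.*

*Proof.* Suppose all the cells reached are products. If they close up into an $I$-bundle over a closed surface, deleting its boundary lowers the cost.

Otherwise there are at least $n$ of them. For large $n$, a neighborhood of a tree joining their edge segments gives a product $D\times I$, where $D$ is a disk with $\varepsilon w(D)>1$. Replacing $D\times\partial I$ by $\partial D\times I$ creates no sphere, and changes the cost by $2-2\varepsilon w(D)<0$. This is again a contradiction.

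The last statement follows because each cell has at most four neighbors, and there are boundedly many non-product cells near $\Delta$. ∎

Say that regions *converge* if, on each finite union of tetrahedra, they are eventually normal and normally isotopic to the limit. A limit of minimizing regions is minimizing. Indeed, a modification of the limit which creates no sphere can be performed on the late terms of the sequence. Any sphere it creates there passes through many tetrahedra, and so has $\varepsilon w\ge2$.

For $s\in\Gamma\cdot0$, exhaust the cusps of height at most $s$ by compact surfaces $O_1\subset\operatorname{int}O_2\subset\cdots$. By Lemma 3, a subsequence of the $C(O_n)$ converges. Let $\mathcal C$ be the closure of the set of all limits obtained in this way, for all $s$ and all exhaustions. It is a compact, $\Gamma$-invariant family of normal minimizing regions. Some member has non-empty frontier, because $h$ is not constant.

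*Any two members of $\mathcal C$ can be normally isotoped to be nested, with disjoint frontiers.* For if $s\le s'$, each term of an exhaustion for $s$ lies in the interior of the late terms of an exhaustion for $s'$. Lemma 2 then nests the two limits on any finite union of tetrahedra, and this property passes to further limits. The points on an edge can be interleaved in only finitely many ways, so a diagonal argument gives a global nesting.

### The lamination

We now put all these regions in position at once. Let $F$ be a normal surface without boundary. To each $p\in F\cap e$ and each end $v$ of $e$ we assign a coordinate $d_v(p)\in[0,1]$, the two coordinates of $p$ summing to $1$.

In each face incident to $e$, counted with multiplicity, a normal arc runs from $p$ to a point $p'$ on another edge. Let $u$ be the end of that edge at the corner which the arc cuts off. The face *votes* for $d_u(p')/3$ if this corner is at $v$, and for $1-d_u(p')/3$ otherwise. We require $d_v(p)$ to be the mean of the votes.

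This is a fixed point problem for a contraction of ratio $1/3$. It has a unique solution, found by iterating from the constant $1/2$. The solution is equivariant, and depends continuously on $F$.

If $p$ is nearer to $v$ than $q$ is, induction on the iteration shows that each vote for $p$ is at most the corresponding vote for $q$. So $d_v(p)\le d_v(q)$. Equality forces all the votes to agree. The arcs from $p$ and $q$ are then parallel, and their far ends again have equal coordinates. Hence equality holds only if the two sheets are parallel everywhere. By Lemma 3, this cannot happen within the frontier of a member of $\mathcal C$.

Use these coordinates to place the points of each such frontier in the middle third of the edges. Join them by straight arcs. Fill in with flat triangles, and with quadrilaterals bent along a diagonal chosen once for each quadrilateral type in $X$.

Apply the previous comparison to the union of two disjoint frontiers. We see that the members of $\mathcal C$ are now nested as sets, and that components of their frontiers are either disjoint or equal. Since $\mathcal C$ is compact,
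$$\hat\Lambda=\bigcup_{C\in\mathcal C}\operatorname{fr}C$$
is a $\Gamma$-invariant lamination. Co-orient each $\operatorname{fr}C$ out of $C$. This is consistent by nesting, and continuous by compactness. So $\hat\Lambda$ covers a non-empty, co-oriented normal lamination $\Lambda\subset\operatorname{int}X$.

Nesting has the following consequence.

$(\dagger)$ *Let $W$ be a component of $\hat X\setminus\hat\Lambda$. Any finitely many boundary leaves of $W$ which are co-oriented into $W$ lie in the frontier of one minimizing region disjoint from $W$. The same holds for leaves co-oriented out of $W$.*

For the first statement, take the largest of the members of $\mathcal C$ from which the leaves come. For the second, take the complement of the smallest.

We need one more property of these frontiers.

**Lemma 4.** *Let $F$ be the frontier of a normal minimizing region. Let $D\subset\operatorname{int}\hat X$ be an embedded disk with $\partial D\subset F$ and $\varepsilon w(D)<1$. If $D\cap F=\partial D$, or if $\partial D$ bounds a disk in $F$, then $\partial D$ bounds a disk in $F$ of weight at most $w(D)$.*

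*Proof.* If $D\cap F=\partial D$, compress. Outcomes (a) and (c) lower the cost, so (b) holds, and minimality gives $w(D')\le w(D)$.

Now suppose $\partial D$ bounds $D'\subset F$. Both disks give $\partial D$ the same framing, namely its Seifert framing in the universal cover. So we may assume $\operatorname{int}D$ meets $F$ transversely in circles. We induct on their number, the case of no circles being done.

By the first case, each circle innermost in $D$ bounds a disk in $F$ no heavier than its disk in $D$. Let $E$ be a lightest disk in $F$ bounded by one of the circles, and innermost among such. Then $E$ is no heavier than any subdisk of $D$ bounded by one of the circles.

If $E$ contains $\partial D$, it contains $D'$ and we are done. If not, $E\cap D=\partial E$. Exchange the subdisk of $D$ bounded by $\partial E$ for a copy of $E$ pushed off $F$. This removes a circle without raising $w(D)$. ∎

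## §3 The complement of the lamination

Call a co-oriented lamination in $\operatorname{int}X$ *admissible* if it is non-empty, has no compact leaf, and cuts $X$ into the union of:

- a compact taut sutured manifold $(G,\gamma)$, with $R(\gamma)$ lying on leaves and with $\partial X$ as its only toral suture;
- products $E\times I$, where $E$ is connected and non-compact with compact (possibly empty) boundary, and where the annuli $\partial E\times I$ are glued to the annular sutures.

**Proposition 1.** *If $\varepsilon$ is small enough, then $\Lambda$ is admissible.*

Thicken the edges and faces to handles, and cut $X$ open along $\Lambda$. The pieces of handles lying between parallel disks form an $I$-bundle $\mathcal B$. Call the rest $G_0$.

Up to isotopy preserving the edges, $G_0$ depends only on which types of normal disk occur. So it belongs to a finite list independent of $\varepsilon$. The vertical boundary $\partial_v\mathcal B=\mathcal B\cap G_0$ consists of annuli. Every component of $\mathcal B$ meets $G_0$, since sheets which are everywhere parallel have equal coordinates.

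Consider all the possible boundary curves of $\partial_v\mathcal B$. For each one whose lift bounds an embedded disk in $\hat X$, choose such a disk. Let $w_0$ be an upper bound for the weights of the chosen disks.

Call a component of $\mathcal B$, and each of its lifts, *large* if the component contains more than $w_0$ edge segments. Let $G$ be the union of $G_0$ and the other components of $\mathcal B$. Then $G$, together with its edge segments and the co-orientation of its horizontal boundary, still belongs to a finite list independent of $\varepsilon$. Write $R_+$ and $R_-$ for the parts of the horizontal boundary co-oriented out of and into $G$.

Let $M$ be a component of a member of the list for which the vertical annuli form a sutured structure $\gamma$, with $\partial X$ counted as a toral suture. A *competitor for $R_-$* is a surface $S\subset M$ without spheres which is the frontier of a compact $Z\subset M$ such that:

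- $Z$ contains $R_-$, and misses $R_+$ and $\partial X$;
- $Z$ meets each annular suture in the half adjacent to $R_-$.

Competitors for $R_+$ are defined symmetrically.

If $M$ is irreducible, some competitor realizes the Thurston norm of $[R_-]\in H_2(M,\gamma)$. To see this, take a norm-minimizing surface and cancel its excess boundary curves along $\gamma$. It is dual to a locally constant integer function on its complement, equal to $0$ on $R_-$ and $1$ on $R_+$. Let $Z$ be the closure of the set where this function is at most $0$. Remove a collar of $\partial X$ if necessary, and delete spheres.

For each $M$ and each sign, choose *test surfaces*: a compressing disk for $R_\pm$ if there is one, and a norm-minimizing competitor if $M$ is irreducible. **Fix $\varepsilon$ so that $\varepsilon w_0<1$, and $\varepsilon w(S)<1$ for every test surface $S$.**

Lemma 4 now gives the following.

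$(*)$ *In $\hat X$, no component of the horizontal boundary of a large bundle lies in a disk in a leaf.*

Otherwise one of its boundary curves would bound a disk in the leaf containing it. That disk would have weight at most $w_0$, whereas the component has weight greater than $w_0$.

The proof of Proposition 1 takes five steps.

**(1) On each large bundle, the co-orientation points in at one end of the fibers and out at the other.** Thus the large bundles are products, and $G$ is a sutured manifold.

Suppose not, and let $\mathcal E$ be a lift of an offending bundle. By $(\dagger)$, its horizontal boundary lies in the frontier $F$ of a minimizing region $C$, with $\mathcal E$ outside $C$. If $\mathcal E$ is not compact, the tubing move of Lemma 3 lowers the cost. So $\mathcal E$ is compact.

Suppose some annulus $A$ of $\partial_v\mathcal E$ has a boundary curve bounding no disk in $F$. Add to $C$ a collar of $A$ in $\mathcal E$ containing an edge segment. This exchanges two annuli of $F$ for two others, preserving $\chi$ and lowering $w$. A new sphere would require two of the remaining pieces of $F$ to be disks. One curve of $\partial A$ bounds no disk, and the other bounds at most one, so there is no new sphere. This contradicts minimality.

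So every boundary curve of $\partial_v\mathcal E$ bounds a disk in $F$. By $(*)$, these disks lie outside the horizontal boundary of $\mathcal E$, and with it they make up closed components of $F$. Adding $\mathcal E$ to $C$ turns these components into spheres. Deleting the spheres leaves a region of lower cost, again a contradiction.

**(2) $G$ is irreducible, and $R_\pm$ is incompressible.**

A sphere in $G$ bounds a ball in $X$. A leaf in this ball would lift to a compact component of a minimizing frontier, lying in a ball, and this could be deleted. So the ball misses $\Lambda$. Hence it misses the large bundles, and lies in $G$.

If $R_\pm$ compresses, lift the test disk to $\hat X$. By Lemma 4, its boundary bounds a disk in a leaf. By $(*)$, that disk lies in the preimage of $R_\pm$, a contradiction.

It follows that a suture bounds a disk in a component $M$ of $G$ only if $M$ is a ball with one suture.

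**(3) In each component $M$ of $G$, every competitor $S$ for $R_\pm$ satisfies $c(S)\ge c(R_\pm)$. Consequently $G$ is taut.**

By symmetry we treat $R_-$. Let $\hat M$ be a component of the preimage of $M$, and let $\hat Z,\hat S\subset\hat M$ be the preimages of $Z,S$. The deck group of $\hat M$ is a subgroup of $\Gamma$, so it is amenable. Choose a Følner sequence in it, of sizes $N_n$.

Triangulate $Z$, and let $Z_n$ be a regular neighborhood in $\hat Z$ of the corresponding $N_n$ translates of a fundamental domain. The frontier $Y_n$ of $Z_n$ in $\hat Z$ has $o(N_n)$ simplices. By $(\dagger)$, the leaves meeting $Z_n$ lie in the frontier of one minimizing region $C$ on their other side. Passing from $C$ to $C\cup Z_n$ changes the cost by
$$N_n\bigl(c(S)-c(R_-)\bigr)+o(N_n).$$

We must account for spheres. A new sphere missing $Y_n$ would be assembled, along vertical annuli, from components of $\hat S$ and pieces of leaves. At least two of these would be disks. Each piece of a leaf contains a horizontal boundary component of a large bundle, so by $(*)$ it is not a disk. By (2), $\hat S$ has no disk component unless $\hat M$ is a ball with one suture, and then it has only one.

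So every new sphere meets $Y_n$. There are $o(N_n)$ of them, and deleting each costs at most $2$. Divide by $N_n$ and let $n\to\infty$ to obtain $c(S)\ge c(R_-)$.

A ball with one suture is taut. For any other $M$, neither $R_-$ nor the norm-minimizing test surface $S$ has disk or sphere components. We have
$$-\chi(R_-)\le-\chi(S)+\varepsilon w(S)<-\chi(S)+1,$$
so $R_-$ is norm-minimizing. The same holds for $R_+$.

**(4) $\Lambda$ has no compact leaf.**

If a component $M$ of $G$ misses $\partial X$, then a copy of $R_+$ is a competitor for $R_-$, and vice versa. So $c(R_+)=c(R_-)$. Tautness gives $\chi(R_+)=\chi(R_-)$, and hence $w(R_+)=w(R_-)$.

A compact leaf $L$ separates $X$. Let $X_1$ be the side missing $\partial X$, and say $L$ is co-oriented out of $X_1$. The edges meet $X_1$ in $w(L)/2$ arcs. Along each arc the co-orientation of $\Lambda$ starts out pointing backward and ends pointing forward. By (1), it reverses only across segments lying in $G$.

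A reversal from backward to forward contributes $2$ to $w(R_+)-w(R_-)$. The opposite reversal contributes $-2$, and other segments contribute $0$. Summing over the components of $G$ in $X_1$ gives $0=w(L)$. This is impossible for a normal surface.

**(5) The compact large bundles can be absorbed into $G$.**

We use the following result ([Ga1, Lemma 3.5], [Ga2, Lemma 0.4]).

> **(G1)** If a sutured manifold decomposition has a taut result, then the original sutured manifold is taut. Here no boundary curve of the decomposing surface may bound a disk in $R(\gamma)$, or be the boundary of a disk component of that surface lying in $R(\gamma)$.

First transfer each component of $G$ which is a ball with one suture to the adjacent large bundle. The base of the enlarged bundle is not a disk, by $(*)$, and is not closed, by (4).

Now add the compact bundles to what remains of $G$. The result decomposes along product annuli into taut pieces. By $(*)$ and (2), no boundary curve of these annuli bounds a disk in a leaf. So the result is taut, by (G1). The bundles left over have non-compact bases, and Proposition 1 is proved. ∎

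## §4 Persistence

Theorem B, and hence Theorem A, follows from Proposition 1 and the next result.

**Proposition 2.** *An admissible lamination $\Lambda$ in the exterior of a knot $K\subset S^3$ satisfies the conclusions of Theorem A.*

We use two more results of Gabai.

> **(G2)** [Ga1, Theorems 4.2 and 5.1] A connected taut sutured manifold with $R(\gamma)\ne\emptyset$ has a hierarchy whose surfaces are connected and have non-empty boundary. The hierarchy yields a co-oriented foliation, tangent to $R(\gamma)$ and transverse to $\gamma$, with no Reeb annuli in $\gamma$.

When a decomposition is undone in Gabai's construction, each leaf that gets extended either reaches $\gamma$ or spirals onto $R(\gamma)$. A closed leaf can therefore come only from a closed component of $R(\gamma)$ or of a decomposing surface. Foliations here are $C^0$, and their leaves can be smoothed [Ca].

An *$I$-cobordism* between two tori is a compact 3-manifold bounded by them, into whose first homology the first homology of each injects.

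> **(G3)** [Ga2, Theorem 1.8 and its proof; see also Ni, §2] Let $(M,\gamma)$ be connected and taut, with a toral suture $P$, and with $R(\gamma)$ non-empty and without closed components. There is a sequence of taut decompositions along surfaces missing $P$, whose separating components are product disks. It ends in products together with one piece $(H,\delta)$. Here $H$ is an $I$-cobordism from $P$ to a torus $P'$, which carries a non-empty family $\delta$ of essential annular sutures.

Gabai states this for manifolds with toral boundary in which the relevant $I$-cobordisms are products. To obtain the form above, remove from $M$ a maximal $I$-cobordism, which exists by Haken finiteness, and double along $R(\gamma)$.

*Proof of Proposition 2.* Apply (G3) to the component of $G$ containing $P=\partial X$, and put $V=H\cup N(K)$.

*Claim. Let $Q$ be a compact, orientable, irreducible 3-manifold with boundary $P'$, in which the cores of $\delta$ bound no disk. Then $\Lambda$ extends to a co-oriented taut foliation of $(S^3\setminus\operatorname{int}V)\cup Q$.*

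The sutured manifold $(Q,\delta)$ is taut. By (G1), so is the result of replacing $H$ by $Q$ in $G$. Foliate its components by (G2). There are no closed leaves, since $\Lambda$ has no compact leaf and so $R(\gamma)$ has no closed component.

Each annular suture is now foliated as the suspension of a homeomorphism of $I$. In each product $E\times I$ the base is non-compact, so its boundary circles represent part of a free basis of $\pi_1(E)$. The prescribed boundary holonomies therefore extend to a foliation of $E\times I$ transverse to the fibers.

Together with $\Lambda$, this gives a co-oriented foliation with no compact leaf. Such a foliation is taut, which proves the claim.

By Novikov's theorem [No], $S^3$ has no taut foliation. Taking $Q=V$, we conclude that the cores of $\delta$ bound disks in $V$. So $V$ is a solid torus with meridian $\delta$.

Moreover $V$ is knotted. Otherwise a solid torus $Q$ with a different meridian would again give $S^3$.

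Since $H$ is an $I$-cobordism, $K$ has non-zero winding number $m$ in $V$. In $H_1(H)$, the curve $\delta$ is $m$ times the meridian of $K$.

Now let $r\ne1/0$, and let $Q$ be the result of $r$-surgery on $K$ in $V$. Then $\delta$ has infinite order in $H_1(Q)$, so it bounds no disk. By Scharlemann [Sc], surgery on a knot of non-zero winding number in a solid torus is reducible only if the knot is cabled and the slope is that of the cabling annulus. In every other case the claim applies, and gives the required foliation of $K(r)$.

If $K$ is hyperbolic, the incompressible torus $P'$ is parallel to $\partial X$. So $H=T^2\times I$, and $Q$ is a solid torus. Complete the sequence in (G3) by a meridian disk of $Q$. This is the hierarchy from which [Ga2, Theorem 1.8] builds a foliation transverse to the core of the surgery. None of its surfaces has a closed component, because closed surfaces in $X$ separate. So we may use this foliation in the proof of the claim. ∎

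## §5 Returning to Seifert surfaces

We now prove Theorem C. Let $F$ be a least genus Seifert surface for a knot $J$, of genus $g$. Let $M_F$ be its complementary sutured manifold, with horizontal boundary $F_+\cup F_-$. We take the following facts from [Br2].

- The branched surface $B_F$ is co-oriented and fully carries a lamination $\mathcal L$. It carries no closed surface, and has no surface of contact.
- Its complement in $S^3$ is $M_F$ with one 1-handle attached to $F_+$ and another attached to $F_-$.
- The knot $K'$ lies in this complement, and meets each of the two cocore disks $D_1,D_2$ once.
- All non-trivial surgeries on $K'$ are irreducible.

By the first fact, $\mathcal L$ has no compact leaf, and its complement in $N(B_F)$ consists of products with non-compact bases. So $\mathcal L$ is admissible provided that $M_0$, the exterior of $B_F\cup K'$, is taut.

The frontier of a neighborhood of $D_1\cup D_2\cup K'$ consists of two product annuli. Decompose $M_0$ along them. One piece is $T^2\times I$, with a toral suture and two meridional sutures, and this is taut. The other piece, $M'$, is $M_F$ with two arcs from $F_+$ to $F_-$ drilled out. It is irreducible, and its sutures are $J$ and the meridians $m_1,m_2$ of the arcs.

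Let $S\subset M'$ be an oriented surface with boundary $J\cup m_1\cup m_2$. Cap off $m_1$ and $m_2$ in $M_F$. A closed surface in $M_F$ separates, and $\partial M_F$ is connected, so a closed surface cannot meet either arc just once. Hence $m_1$ and $m_2$ lie on the component of $S$ containing $J$.

That component caps off to a Seifert surface for $J$, so its genus is at least $g$. Thus the horizontal boundary of $M'$ is incompressible and norm-minimizing. By (G1), $M_0$ is taut.

Proposition 2 now applies. Its exceptional case would be a reducible surgery, and so does not occur. ∎

The three methods given in [Br2] for finding an incompressible Seifert surface all produce surfaces of least genus. Theorem C therefore covers every knot obtained from them.

## §6 Some examples

Normalize $\Delta_K$ to be symmetric, with $\Delta_K(1)=1$. If its leading coefficient is negative, it has a root greater than $1$. So Theorem A applies to *every knot whose normalized Alexander polynomial has negative leading coefficient*. Small examples are $4_1$, $6_1$, $6_2$, $9_{42}$ and $9_{46}$. It applies equally to every knot sharing a polynomial with one of these, however complicated its diagrams and Seifert surfaces may be.

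A genus one knot whose Seifert matrix has determinant $d$ has polynomial $dt^2+(1-2d)t+d$. This has a positive root exactly when $d<0$. So we cover *every genus one knot of signature zero with non-trivial Alexander polynomial*.

Clay and Rolfsen [CR] show that the polynomial of a non-trivial fibered knot with bi-orderable group has a positive root. Theorem A applies to all of these knots as well.

A satellite with pattern $P$, companion $J$ and winding number $m$ has polynomial $\Delta_P(t)\Delta_J(t^m)$. It inherits a positive root from its pattern, and also from its companion if $m\ne0$. In particular the cables of the figure-eight knot satisfy our hypothesis. Their reducible surgeries show that the exception in Theorem A cannot be removed.

## §7 Concluding remarks

We have not proved the full conjecture of Delman and Roberts. A positive root is not necessary for its conclusion: the knot $5_2$ is persistently foliar, and its polynomial has no real root.

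The natural next statement is Theorem B without the word "amenable". We have not been able to prove or disprove it. Amenability enters only in step (3) of §3, but our limiting procedure needs it. In the universal cover of a hyperbolic knot exterior, the minimizers may simply converge to collars of the low cusps, and then $\Lambda$ is a boundary-parallel torus. Some other way of selecting the minimizing regions would be required.

We also do not know whether Theorem C holds for an incompressible Seifert surface which is not of least genus. Brittenham's lamination is still persistent in that case, but its complement need not be taut.
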